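\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\TT}{\mathbb T}
\newcommand{\T}{\mathcal T}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\G}{\mathcal G}
\newcommand{\Reff}{R_{\rm eff}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The resistance exponent of critical branching random walk]{Existence and universality of the resistance exponent of the oriented critical branching random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $d=3,4,5$ we prove that the space-time trace of a critical branching random walk conditioned to survive has a resistance exponent. The resistance to generation $n$ is $n^{\zeta+o(1)}$, almost surely and in mean, where $\zeta<1$ depends only on $d$. Consequently the spectral dimension of the trace exists, is universal, and equals $4/(2+\zeta)>4/3$. The existence of the exponent was left open by J\'arai and Nachmias.
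\end{abstract}
\maketitle

\section{{\bf Introduction}}

Condition a critical branching random walk (BRW) on $\Z^d$ to survive forever, and join the space-time position of each particle to the positions of its children. The resulting multigraph in $\Z^d\times\Z_+$ is the \emph{trace}. We regard its edges as unit resistors and write $\Reff(n)$ for the resistance between the origin $o$ and generation $n$.

For $d>6$ this resistance is of order $n$, and the trace has the Alexander--Orbach spectral dimension $4/3$, by Barlow, J\'arai, Kumagai and Slade \cite{BJKS}. J\'arai and Nachmias \cite{JN} proved that $\E\Reff(n)=O(n^{1-\alpha})$ for some $\alpha>0$ when $d\le5$. J\'arai and Mata L\'opez \cite{JM} obtained a logarithmic gain at $d=6$. These upper bounds do not show that the resistance follows a power law, and the conclusion about the spectral dimension in \cite{JN} is conditional on the existence of an exponent. We prove that the exponent exists and does not depend on the details of the model.

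\begin{theorem}\label{main}
For each $d\in\{3,4,5\}$ there is $\zeta=\zeta(d)\in[0,1)$ such that, for all progeny and step distributions as in Section \ref{ss:model},
$$\E\Reff(n)=n^{\zeta+o(1)}\qquad\text{and}\qquad \Reff(n)=n^{\zeta+o(1)}\quad\text{almost surely.}$$
\end{theorem}

\begin{theorem}\label{walk}
In the same setting, for almost every trace, the simple random walk started at $o$ reaches generation $n$ in mean time $n^{2+\zeta+o(1)}$, and is at $o$ at time $2t$ with probability $t^{-2/(2+\zeta)+o(1)}$. Thus the spectral dimension is $4/(2+\zeta)$.
\end{theorem}

For exactly self-similar objects, exponents can be obtained by soft arguments. B\"aumler and Hutchcroft \cite{BH} do this for mean distances and resistances in a class of random quotients of the line that includes Brownian traces. Shiraishi \cite{Sh} treats distances in the three dimensional Brownian trace. Both papers leave open the passage to lattice walks. For planar critical percolation the resistance has a scaling limit \cite{DMMY}, by methods specific to the plane.

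The difficulty on the lattice comes from near misses. However well two models are coupled, there are many places where two branches meet in one model and barely miss in the other, and the current might favour exactly these places. Our main step, Theorem \ref{stable}, shows that joining \emph{all} nearby particles does not change the exponent. We add the new edges gradually and compare the derivative of the resistance with the resistance itself. As in Aizenman and Grimmett \cite{AG}, the comparison is made by local modifications. The first modification shows that a near miss is polynomially rare, even after weighting by its electrical influence. It uses a first-intersection count in the manner of Lawler \cite{La}. The second grafts onto the tree a wire whose resistance nearly matches the resistance across the gap. The energy dissipated in the wire then bounds the influence of the gap, and energies add up to the total resistance. No cut points are needed.

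\smallskip
\noindent{\bf Remark 1.} The inequality $\zeta<1$ is the theorem of \cite{JN}. Universality and projection give $\zeta(3)\le\zeta(4)\le\zeta(5)$.

\noindent{\bf Remark 2.} We do not compute $\zeta$, and we do not treat $d\le2$ or oriented percolation. The assumption $d\le5$ enters through Lemma \ref{hit}, and $d\ge3$ through Lemmas \ref{density} and \ref{goodscales}.

\subsection{The incipient infinite branching random walk}\label{ss:model}
The progeny distribution $p$ has mean $1$, variance $\sigma^2>0$ and an exponential moment. The step distribution is symmetric and has an exponential moment, and its support generates $\Z^d$. We apply a linear map to make its covariance the identity.

The conditioned tree $\T$ has a \emph{backbone} $V_0,V_1,\dots$. Each $V_i$ has $j$ further children with probability $(j+1)p(j+1)$, and these start independent Galton--Watson trees, the \emph{side trees} \cite{Ke}. Each tree edge carries an independent step and contributes one edge to the trace. We write $\PP,\E$ for laws with a backbone and $P,E$ for \emph{ordinary}, unconditioned trees. For a function $F$ of the first $n$ generations and a marked vertex,
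\begin{equation}\label{many}
\E F(\T,V_n)=E\sum_{v\text{ in generation }n}F(\T,v).
\end{equation}
The \emph{family} of a vertex consists of that vertex, its \emph{founder}, and all its descendants. A \emph{line} is a line of descent.

\subsection{Electrical resistance}
See \cite{LP} for background. In a finite connected network with terminals $a,b$, let $f$ be the potential of the unit current from $a$ to $b$. Its energy equals the resistance between $a$ and $b$. Write $v_{xy}=f(x)-f(y)$, and write $R_{xy}$ for the resistance between $x$ and $y$. For a subnetwork $H$,
\begin{equation}\label{local}
v_{xy}^2\le (\text{resistance between $x,y$ in $H$})\cdot(\text{energy of $f$ in $H$}).
\end{equation}
Adding an edge of resistance $\rho$ between $x$ and $y$
\begin{equation}\label{rankone}
\text{multiplies $v_{xy}$ by }\frac{\rho}{\rho+R_{xy}}\quad\text{and lowers $R_{ab}$ by }\frac{v_{xy}^2}{\rho+R_{xy}}.
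\end{equation}

\begin{lemma}\label{elec}
(i) Short each of the disjoint vertex sets $W_1,\dots,W_m$ to a point, and mark the new quantities by tildes. For $x\in W_1$ and $y\in W_2$,
$$|\tilde v_{xy}-v_{xy}|\le2\sum_i\osc_{W_i}f,\qquad R_{xy}^{1/2}\le\tilde R_{xy}^{1/2}+\sum_i\max_{u,u'\in W_i}R_{uu'}^{1/2}.$$
(ii) Suppose a network is obtained from another one, marked by primes, by adding edges from $x$ to a set $S$. Then for every $y$ and $\rho>0$,
$$\frac{v_{xy}^2}{\rho+R_{xy}}\le\sum_{u\in S\cup\{x\}}\frac{(v'_{uy})^2}{\rho+R'_{uy}}.$$
\end{lemma}

\begin{proof}
(i) Let $g$ be the potential of the unit current from $W_1$ to $W_2$ in the shorted network, viewed on the original one. Let $Lg(u)$ be the current leaving $u$. By reciprocity, $\tilde v_{xy}=g(a)-g(b)=\sum_uf(u)Lg(u)$. The function $Lg$ vanishes off the $W_i$. Its sum is $1$ over $W_1$, $-1$ over $W_2$ and $0$ over the other $W_i$. Also $\sum_{W_i}|Lg|\le2$, since at most one unit of current enters a vertex. This gives the first bound.

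For the second, take a function of energy $1$ whose values at $x$ and $y$ differ by $R_{xy}^{1/2}$. Its values on $W_i$ lie in an interval of length $\max_{u,u'\in W_i}R_{uu'}^{1/2}$. Compose it with the $1$-Lipschitz map that collapses these intervals.

(ii) Let $g$ be the potential of the unit current from $x$ to $y$, with $g(y)=0$. Since $g$ is maximal at $x$, the added edges carry currents $\alpha_u\ge0$ from $x$ to $u\in S$, and $\alpha_x=1-\sum_S\alpha_u\ge0$. Hence $g=\sum\alpha_ug'_u$, where $g'_u\ge0$ is the corresponding potential from $u$ to $y$ in the primed network. Therefore $v_{xy}=\sum\alpha_uv'_{uy}$ and
$$\rho+R_{xy}\ge\rho+\sum_{u,u'}\alpha_u\alpha_{u'}g'_u(u')\ge\sum_u\alpha_u^2(\rho+R'_{uy}).$$
Now apply Cauchy--Schwarz.
\end{proof}

\subsection{Brownian approximations}\label{ss:bbm}
Let $\N$ be the excursion measure of the Brownian snake \cite{LG}, normalized by $\N(\text{height}>h)=1/h$. Let $\TT$ consist of an infinite Brownian backbone with excursions attached at rate $2\N$. It is invariant under Brownian scaling.

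The points of $\TT$ that have descendants one time unit later form a branching Brownian motion (BBM) with a backbone \cite{NP}. Ordinary particles split in two at rate $1$ and die at rate $1$, and the backbone emits them at rate $2$. In the same way, a single excursion of height greater than $1$ gives an ordinary BBM. It survives for time $t$ with probability $1/(1+t)$, and \eqref{many} holds for it.

Fix $n$. A \emph{vertex} is a BBM particle at one of the times $0,1,\dots,n$. It is joined by a unit resistor to its ancestor at the previous integer time. A \emph{scale} is a number $8^i$ with $i\ge0$.

\smallskip
\noindent{\bf Definition.} Two distinct vertices of the same generation \emph{touch} if they are within distance $1$. For a scale $\ell$, they are \emph{$\ell$-near} if their generation is in $\ell\Z$, they are within distance $\sqrt\ell\log^2n$, and both have descendants $\lfloor\ell/2\rfloor$ time units later.

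\smallskip
We consider two networks. In the first, each touching pair independently receives a unit resistor, called a \emph{base link}, with probability $\mu=(\log n)^{-10}$. In the second, every $1$-near pair receives a unit resistor. Let $r^-(n)$ and $r^+(n)$ be the respective mean resistances between $V_0$ and $V_n$. Most of the paper is devoted to the following comparison.

\begin{theorem}\label{stable}
There is an absolute constant $C_0$ such that, for every $\kappa\in(0,1/10)$ and all large $n$,
$$r^-(n)\le n^{C_0\kappa}\,r^+\big(n-\lfloor n^\kappa\rfloor^2\big).$$
\end{theorem}

The exponent of Theorem \ref{main} will be
\begin{equation}\label{zeta}
\zeta=\liminf_{n\to\infty}\frac{\log r^+(n)}{\log n},
\end{equation}
which depends only on $d$.

\section{{\bf Setting up the comparison scheme}}\label{s:setup}

Throughout, $\Lambda$ denotes a quantity bounded by a fixed power of $\log n$. It may change from line to line.

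The next definitions apply both to the lattice trace and to the BBM with links placed by a time-homogeneous rule. A vertex $u$ and its descendants in the next $\ell$ generations span a subnetwork. Let $D_\ell(u)$ be the largest resistance from $u$ within it. For $u=V_0$ write $D_\ell$, and let $R_\ell$ be the resistance from $V_0$ to $V_\ell$ within it. For a parameter $\gamma\in(0,1)$ put
$$a(\ell)=\E R_\ell,\qquad \bar a(\ell)=\max_{1\le j\le\ell}(\ell/j)^\gamma a(j).$$
Cutting the backbone into segments bounds $R_\ell$ by a sum of independent variables of the same kind. Hence $a$ is subadditive. Also $R_\ell\ge1/\deg V_0$. It follows that
\begin{equation}\label{abar}
c\le a(\ell)\le\bar a(\ell)\le\ell,\quad \bar a(j)\le(j/\ell)^\gamma\bar a(\ell)\ \ (j\le\ell),\quad \bar a(8\ell)\le64\,\bar a(\ell).
\end{equation}
Call $j$ a \emph{record} if $\bar a(j)=a(j)$. If $\ell^{-\gamma}\bar a(\ell)$ is larger at $\ell''$ than at $\ell'$, then $(\ell',\ell'']$ contains a record.

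The following two theorems connect the lattice trace to the Brownian networks. In both, $a$ and $\bar a$ refer to the lattice.

\begin{theorem}[Lower bound]\label{lower}
For large $n$ there is $m\in[n/\Lambda,n]$ with $r^+(m)\le\Lambda\,a(n)$.
\end{theorem}

\begin{theorem}[Recursion]\label{recursion}
For each $\gamma$ and all large $N$ there is $m_0$ such that
$$a((N+1)m)\le N^{\gamma}\,r^-(N)\,\bar a(m)\qquad\text{for } m\ge m_0 .$$
\end{theorem}

\subsection{The interpolation}
Fix $\kappa$ and put $k=\lfloor n^\kappa\rfloor$. Let $\rho=k^{C_1}$, where $C_1$ is a large absolute constant. For $\lambda\in[0,\log^2n]$, start from the network with base links. On each $1$-near pair of generation at most $n-k^2$, add an independent Poisson($\lambda$) number of \emph{extra links} of resistance $\rho$. After time $n$ we let the backbone continue as an ordinary particle, which does not affect the network.

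The terminals are $V_0$ and $V_n$, and $\RR$ is the resistance between them. Define
$$I_{xy}=\frac{v_{xy}^2}{\rho+R_{xy}},\qquad S_\ell=\sum_{\substack{\{x,y\}\ \ell\text{-near}\\ \text{generation}\,\le\, n-k^2}}I_{xy}.$$
By \eqref{rankone},
\begin{equation}\label{russo}
-\frac{d}{d\lambda}\E\RR=\E S_1 .
\end{equation}
The next two estimates hold for large $n$, uniformly in $\lambda$.

\begin{theorem}[Analysis of near pairs]\label{wires}
For every $w\in(0,\kappa/3]$ and every scale $\ell\in[k,k^{3/2}]$ we have $\E S_\ell\le n^{7w}\,\E\RR$.
\end{theorem}

\begin{theorem}[Analysis of near misses]\label{gain}
There is $c_1=c_1(\kappa)>0$ such that
$$\E S_1\le n^{-c_1}\Big(\E\RR+\sum_{\text{scales }\ell\in[k,k^{3/2}]}\E S_\ell\Big).$$
\end{theorem}

\noindent{\bf Proof of Theorem \ref{stable} assuming Theorems \ref{wires} and \ref{gain}.}
Take $w=\min(\kappa/3,c_1/20)$. Then $\E S_1\le n^{-c_1/2}\E\RR$. By \eqref{russo}, $\E\RR$ drops by a factor of at most $2$ as $\lambda$ goes from $0$ to $\log^2n$. At $\lambda=0$ it equals $r^-(n)$. At $\lambda=\log^2n$ every eligible pair has an extra link with probability $1-o(1/n)$, so $\E\RR\le\rho\,r^+(n-k^2)+k^2+1$. Since $r^+\ge c$, we may take $C_0=C_1+1$. \qed

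\subsection{Conventions}
The random quantities in Sections \ref{s:int}--\ref{s:miss} are bounded by fixed powers of $n$ and of the number of particles born before time $5n$. This number has $q$-th moment $O(n^{2q})$. So we can fix an absolute constant $A$ such that events of probability at most $n^{-A}$ contribute $O(1/n)$ to all our expectations. We call such events \emph{negligible}. As $\E\RR\ge c$, their contributions can be ignored. By \eqref{many} and Cauchy--Schwarz, an event of $P$-probability at most $n^{-2A-2}$ is negligible. We therefore prove negligibility under $P$.

An \emph{$\ell$-box} $Q$ is the product of an interval $[T,T+\ell)$, $T\in\ell\Z$, and a cube of the grid of mesh $\sqrt\ell$. Let $Q^+$ be its enlargement by $5\ell$ in time and $\sqrt\ell\log^2n$ in space. Let $\EE_Q$ be the energy of $f$ on edges with an endpoint in $Q^+$. For each $\ell$,
\begin{equation}\label{overlap}
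\sum_Q\EE_Q\le\Lambda\RR .
\end{equation}

\subsection{Organization}
Sections \ref{s:back}--\ref{s:good} contain the resistance estimates and the geometric estimates. Theorem \ref{wires} is proved in Section \ref{s:wire}, Theorem \ref{gain} in Section \ref{s:miss}, and Theorems \ref{lower} and \ref{recursion} in Section \ref{s:lattice}. Section \ref{s:final} completes the proofs.

\section{{\bf Resistance along the backbone}}\label{s:back}

This section applies to both models. In the Brownian case the constants do not depend on the link parameters.

\begin{lemma}\label{moments}
For $q>2/\gamma$ we have $\E D_\ell^q\le C\,\bar a(\ell)^q$ and $E D_\ell^q\le C\,\bar a(\ell)^q/\ell$.
\end{lemma}

\begin{proof}
We first show $\|R_\ell\|_q\le C\bar a(\ell)$. Cut the backbone into $N$ segments of length at most $2\ell/N$. Rosenthal's inequality for sums of independent nonnegative variables gives
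$$\|R_\ell\|_q\le C_q\Big(N\bar a(\ell)+N^{1/q}\max_{j\le2\ell/N}\|R_j\|_q\Big).$$
Fix $N$ with $C_qN^{1/q}(2/N)^\gamma\le1/2$. The bound follows by induction on $\ell$, using \eqref{abar}.

An interval $[0,t]$ splits into dyadic intervals, at most three of each length, such that those of length $2^i>1$ end by time $t-2^i$. Hence $D_\ell\le3\sum_iM_i$. Here $M_i$ is the largest resistance across a dyadic segment of a line, of length $2^i$, whose endpoint has descendants $2^i$ generations later. For $i=0$ this last condition is omitted. By \eqref{many},
$$E M_i^q\le C\,\ell\,4^{-i}\,\E R_{2^i}^q\le C\ell^{-1}(2^i/\ell)^{\gamma q-2}\,\bar a(\ell)^q .$$
Minkowski's inequality gives the second claim. Under $\PP$, the same argument bounds the resistances from $V_0$ to the backbone vertices. The expected number of side trees is $O(\ell)$, so the first claim follows from the second.
\end{proof}

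The same splitting, applied to Brownian increments, gives for an ordinary BBM and $\ell,u\ge1$
\begin{equation}\label{displ}
P\big(\text{some particle gets $u\sqrt\ell$ away from the start by time }\ell\big)\le C\ell^{-1}e^{-cu^2}.
\end{equation}

\begin{lemma}\label{barrier}
There are $\eta,c_0>0$, depending on $\gamma$, such that for every large record $j$, with $\PP$-probability at least $c_0$, the resistance between generations $\lfloor\eta j\rfloor$ and $j$ is at least $a(j)/8$.
\end{lemma}

\begin{proof}
Put $s=\lfloor\eta j\rfloor$. By Lemma \ref{moments} and Paley--Zygmund, $\PP(R_j\ge a(j)/2)\ge c$. With probability at least $c\eta^C$, no side tree born before time $j-s$ reaches generation $j$. Both events are preserved by deleting subtrees. By Harris' inequality they occur together with probability at least $c\eta^C$.

By Lemma \ref{moments} and \eqref{abar}, the probability that $D_s(V_0)$ or $D_s(V_{j-s})$ exceeds $a(j)/100$ is at most $C_q\eta^{\gamma q}$. Choose $q$ large and then $\eta$ small. With probability at least $c_0$ we then have $R_j\ge a(j)/2$, while generations $0,\dots,s$ and generation $j$ are two sets of resistance diameter at most $a(j)/50$. Short these sets. Lemma \ref{elec}(i) completes the proof, since $(2^{-1/2}-2\cdot50^{-1/2})^2>1/8$.
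\end{proof}

\section{{\bf Intersections and local density}}\label{s:int}

The first lemma is a second moment estimate of the kind used in \cite{JN}. It applies to both models. On the lattice, touching means being at the same site, and if the walk is periodic we assume that the starting points have compatible parities.

\begin{lemma}\label{hit}
For each $B$ there is $c>0$ such that the following holds for large $\ell$. Start two independent ordinary trees at times in $[0,\ell]$, within distance $B\sqrt\ell$ of each other. With probability at least $c\ell^{-2}$, both are extinct at time $4\ell$ and they form at least $c\sqrt\ell$ touching pairs during $[2\ell,3\ell]$. For BBM we may also require that each tree stays within $C(B)\sqrt\ell$ of its starting point.
\end{lemma}

\begin{proof}
Let $Z$ count these pairs, and let $Z'$ be $Z$ times the indicator of extinction. Apply \eqref{many} to both trees. With probability at least $c$, all trees growing from the two marked lines are extinct at time $4\ell$, independently of the positions. The local central limit theorem gives $EZ'\ge c\ell^{1-d/2}$.

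Now take two pairs, at times $t\le t'$, whose lines separate at time $s_1$ in the first tree and $s_2$ in the second. The first pair touches with probability at most $C\ell^{-d/2}$. Given its lines, the second touches with probability at most $C(1+2t'-s_1-s_2)^{-d/2}$. Since $d<6$,
$$EZ^2\le C\ell^{-d/2}\sum_{s_1,s_2\le t\le t'\le3\ell}(1+2t'-s_1-s_2)^{-d/2}\le C\ell^{4-d}.$$
Condition on both trees reaching time $2\ell$, which has probability of order $\ell^{-2}$. Paley--Zygmund then gives $Z'\ge c\ell^{3-d/2}\ge c\sqrt\ell$ with probability at least $c$. The last claim follows from \eqref{displ}.
\end{proof}

From here to the end of Section \ref{s:miss} we work with the BBM. For $z\in\mathbb R^d$ put
$$Y(s,\ell)=\sum_{x\text{ alive at time }s}\phi_\ell(x),\qquad \phi_\ell(x)=\ell^{-1}\big(1+|x-z|/\sqrt\ell\big)^{-5/2}.$$

\begin{lemma}\label{density}
There is $\theta>0$ with the following property. Fix $t$ and $z$. For each of finitely many scales $\ell$, choose at most two times $s\ge0$ with $|s-t|\le5\ell$. Then $E\exp\big(\theta\sum Y(s,\ell)\big)\le C$.
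\end{lemma}

\begin{proof}
Let $1+W(r,x)$ be the exponential moment of the terms with $s>r$, for a BBM started at $(r,x)$. With $\beta$ a Brownian motion started at $(r,x)$, $W$ is the minimal nonnegative solution of
$$W(r,x)=E\Big[\sum_{s>r}\big(e^{\theta\phi_\ell(\beta_s)}-1\big)\big(1+W(s,\beta_s)\big)+\int_r^\infty W(s,\beta_s)^2ds\Big].$$
Let $U(r,x)=1+|r-t|+|x-z|^2$. Since $5/2<d$ and $|s-t|\le5\ell$,
$$\sum_{s>r}E\phi_\ell(\beta_s)\le C\sum_\ell\ell^{-1}\min\{1,(\ell/U)^{5/4}\}\le C/U .$$
The heat kernel is at most a constant times the parabolic distance to the power $-d$, and space-time has parabolic dimension $d+2>4$. Integrating gives $E\int_r^\infty U(s,\beta_s)^{-2}ds\le C/U$. So if $W\le\delta/U$ with $\delta\le1$, the right hand side of the equation is at most $C(\theta+\delta^2)/U$. This is at most $\delta/U$ for suitable small $\delta$ and $\theta$. Iteration from $0$ gives $W\le\delta/U$.
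\end{proof}

\begin{lemma}\label{regular}
There are $c_2=c_2(\kappa)>0$ and a fixed power $J$ of $\log n$ such that the following hold up to time $5n$, outside a negligible event.
\begin{enumerate}
\item[(R1)] For $\ell\ge1$, no line moves more than $\sqrt\ell\log n$ in time $\ell$.
\item[(R2)] For $1\le\ell\le n$, at each integer time, every ball of radius $\sqrt\ell$ contains at most $\ell\log^2n$ particles. At most $\log^2n$ of them have descendants $\ell$ time units later.
\item[(R3)] Let $\ell\le k^{3/2}$ be a scale, let $t\le n-k^2/2$, and let $X,Y$ be the families of two distinct vertices of one generation. If $X\times Y$ contains more than $J$ $\ell$-near pairs up to time $t$, then a base link joins $X$ to $Y$ by time $t+\ell\log^5n$.
\item[(R4)] Let $x,y$ be $1$-near in generation $t\ge k$, with distinct ancestors at time $t-k$. Let $Y$ be the family of the ancestor of $y$ at that time. For $r\in[t-k,t]$, start a new BBM at the ancestor of $x$ at time $r$. Let $h(r)$ be the probability that it is extinct at time $t+k$ and forms more than $J$ touching pairs with $Y$. Then $\int_{t-k}^th(r)\,dr\ge c_2\log n$.
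\end{enumerate}
\end{lemma}

We call a configuration with these properties \emph{regular}.

\begin{proof}
(R1) follows from \eqref{many} and a union bound. For (R2), Lemma \ref{density} bounds the number of particles in the ball by $C\ell\log n$. Each of them survives independently with probability $1/(1+\ell)$.

For (R3) put $s=\ell\lceil\log^4n\rceil$, and go through the times of one residue class modulo $5s$. At each such time reveal the past, and which particles survive for time $\lfloor\ell/2\rfloor$. Choose a maximal matching among the $\ell$-near pairs in $X\times Y$. By Lemma \ref{hit}, each matched pair produces a base link within time $4s$ with conditional probability at least $c\mu(\ell/s)^2\ge1/\Lambda$, independently of the other pairs. The outcomes are known before the next time in the class. So the probability of $\Lambda\log^2n$ trials without a success is at most $e^{-\log^2n}$. There are at most $\Lambda$ residue classes, and by (R2) each vertex lies in at most $\Lambda$ $\ell$-near pairs. A union bound over the founders proves (R3).

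For (R4), call a BBM started at $(\tau,\xi)$ \emph{$s'$-fat} if the following holds. It is extinct at time $\tau+4s'$, and a new BBM started at time $\tau$ from a uniform point of the ball $B(\xi,\sqrt{s'})$ forms $c\sqrt{s'}$ touching pairs with it after time $\tau+s'$ with probability at least $c/s'$. This probability never exceeds $1/s'$, and it vanishes unless the first BBM survives for time $s'$. So by Lemma \ref{hit}, a BBM is $s'$-fat with probability at least $c/s'$, if $c$ is small.

By \eqref{many} and a union bound, we may take the lines of $x$ and $y$ on $[t-k,t]$ to be independent Brownian motions emitting side trees at rate $2$. Let $B$ be large. Call a scale $s\in[k^{1/4},k^{1/2}]$ \emph{useful} if
\begin{itemize}
\item each line stays within $B\sqrt s$ of its endpoint during $[t-4s,t]$, and
\item the line of $y$ emits an $(s/B)$-fat tree during $[t-2s,t-s]$.
\end{itemize}
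The second condition fails with probability at most $e^{-cB}$, independently over scales. For the first, divide the maximal displacement at scale $s$ by $\sqrt s$ and sum over $s$. The result is at most a constant times a sum of $O(\log n)$ independent variables with Gaussian tails. Hence, for $B$ large in terms of $A$ and $\kappa$, at least half of the scales are useful outside a negligible event.

Take a useful $s$ and $r\in[t-4s,t-3s]$, and let the fat tree start at $(\tau,\xi)$. Consider the particles of the new BBM that lie in $B(\xi,\sqrt{s/B})$ at time $\tau$. Let $Z$ count those whose descendants form more than $J$ touching pairs with the fat tree after time $\tau+s/B$. Then $EZ\ge c(B)/s$. Also $Z$ is at most the number of particles at time $\tau$ that survive for time $s/B$, so $EZ^2\le C(B)/s$. Thus $h(r)\ge c(B)/s-1/k\ge c(B)/(2s)$. Each useful scale contributes a positive constant to the integral.
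\end{proof}

In a regular configuration, at most $k^C$ vertices lie within $12k^3$ steps of a given edge. So \eqref{local} gives
\begin{equation}\label{short}
\sum v_{xy}^2\le k^C\RR,
\end{equation}
where the sum is over pairs joined by a path of at most $12k^3$ unit resistors. Here and below, the exponent in $k^C$ is absolute and does not depend on $C_1$.

\section{{\bf Good scales}}\label{s:good}

Our modifications need room in which new branches can avoid the existing ones. Fix an integer $t\le n$, a point $z\in\Z^d$ and a scale $\ell$, and put $T=\ell\lfloor t/\ell\rfloor$. We use \emph{local coordinates}, in which the space-time point $(s,x)$ becomes $((s-T)/\ell,(x-z)/\sqrt\ell)$. Write $B_L$ for the ball of radius $L$ about $0$. An \emph{anchor} is a particle in $B_L$, at a time $\tau\in\{-3,-2,3\}$, that has descendants at time $\tau+1$.

\begin{definition}
Given $H,L,M,\eps$, the scale $\ell$ is \emph{good at $(t,z)$} if there is $h\in B_L$ such that, in local coordinates:
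\begin{enumerate}
\item[(G1)] A family founded at time $-4$ that visits $B_1$ by time $5$ stays in $B_L$ until time $5$.
\item[(G2)] No particle visits $B(h,H)$ during $[-3,5]$.
\item[(G3)] Let $a$ be an anchor at time $\tau$. Every particle within distance $\eps$ of the segment $[a,h]$ during $[\tau-\eps,\tau+\eps]$ has the same ancestor as $a$ at time $-4$.
\item[(G4)] There are at most $M$ anchors at time $3$, and their ancestors at time $3-\eps$ are distinct.
\end{enumerate}
A scale is good at a vertex if it is good at its generation and the point of $\Z^d$ nearest to its position.
\end{definition}

\begin{lemma}\label{goodscales}
Given $H\ge1$ and $w>0$, there are $L,M$ and $\eps\in(0,1/4)$ such that the following holds outside a negligible event. For all $t\le n$ and $|z|\le n$, at most $(w/10)\log n$ of the scales in $[\log^{10}n,t/5]$ fail to be good at $(t,z)$.
\end{lemma}

\begin{proof}
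By a union bound we may fix $t$ and $z$. Let $\ell_i=8^i\le t/5$, and let $s_i^-$ and $s_i^+$ be the times with local coordinates $-4$ and $2$ at scale $\ell_i$. Call $[s_i^-,s_{i-1}^-]$ and $[s_i^+,s_{i+1}^+]$ the \emph{stages} of scale $\ell_i$. They contain the local intervals $[-4,-1]$ and $[2,5]$. The stages have disjoint interiors, and together with $[t-4,t+2]$ they cover an interval. Put $Y_i^\pm=Y(s_i^\pm,\ell_i)$. By Lemma \ref{density},
\begin{equation}\label{sumY}
\sum_i(Y_i^-+Y_i^+)\le C\log n
\end{equation}
outside a negligible event.

\emph{Displacements.} For a particle at local position $\xi$ at the start of a stage, take the largest displacement of its descendants during the stage and divide by $(1+|\xi|)^{1/20}$. Let $F_i^\pm$ be the maximum over the particles. By \eqref{displ}, given the past, $F_i^\pm>u$ has probability at most $CY_i^\pm e^{-cu^2}$ for $u\ge1$. So the conditional mean of $\exp(F_i^\pm-Y_i^\pm)$ is bounded. Together with \eqref{sumY} this gives $\sum_i(F_i^-+F_i^+)\le C\log n$ outside a negligible event. The same bound then holds for the sum of
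$$F_i^*=1+\sum_{j\le i}2^{j-i}(F_j^-+F_j^+).$$
Add the displacements over the stages, and use (R1) on $[t-4,t+2]$. We find that at scale $\ell_i\ge\log^{10}n$, a line whose largest norm during $[-4,5]$ is $m$ moves by at most $F_i^*(1+m)^{1/20}$ during that time.

Choose $M_0$ so that $Y_i^-,Y_i^+,F_i^*\le M_0$ for all but $(w/20)\log n$ scales. At the remaining scales (G1) holds if $L$ is large.

\emph{Events within a stage.} Let $\delta>0$. We claim that, for suitable $M$ and $\eps$, the following events have conditional probability at least $1-\delta$, given a past with $Y_i^\pm\le M_0$:
\begin{enumerate}
\item[(a)] At most $CM_0L^{5/2}/\delta$ of the particles in $B_{2L}$ at the start of the stage survive for one unit of local time.
\item[(b)] For each anchor $a$ of the stage, at time $\tau$, and each $h\in\Z^d\cap B_L$, the following holds. Among the families founded at the start of the stage, only that of $a$ comes within $\eps$ of $[a,h]$ during $[\tau-\eps,\tau+\eps]$.
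\item[(c)] In the later stage, (G4) holds.
\end{enumerate}
Markov's inequality gives (a). The expected number of anchors is at most $C(L)M_0$. The expected number of pairs of anchors at time $3$ with a common ancestor at time $3-\eps$ is at most $C(L)M_0\eps$. This gives (c).

For (b), distinct families are independent. So it suffices to show that a particle started at $\xi$ has a descendant in the $\eps$-neighbourhood of a fixed segment $S\subset B_L$ during $[\tau-\eps,\tau+\eps]$ with probability $o(1)\,\ell_i^{-1}(1+|\xi|)^{-5/2}$, uniformly as $\eps\to0$. By \eqref{displ} it is enough to get $o(1)\,\ell_i^{-1}$.

At time $\tau-1/2$ the mean density of descendants is bounded. After that time we use the fact that a BBM is part of a snake excursion. By scaling and translation invariance, the probability is at most
$$C\ell_i^{-1}\,\N\big[\operatorname{Leb}(K_\eps-S+B_\eps)\big],$$
where $K_\eps$ is the set of positions of the excursion at heights within $\eps$ of $1/2$. As $\eps\to0$, $K_\eps$ decreases to the support of super-Brownian motion at time $1/2$. For $d\ge3$ this support has finite Hausdorff measure for the gauge $r^2\log\log(1/r)$ \cite[Chapter III]{Pe}. Its $(d-1)$-dimensional measure therefore vanishes, and so does that of its projection along $S$. By dominated convergence the $\N$-integral tends to $0$. The convergence is uniform in $S$ by rotation invariance. This proves the claim.

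\emph{Conclusion.} Choose $\delta$ small in terms of $w$ and $A$, and compare with a binomial variable. Outside a negligible event, (a)--(c) fail in at most $(w/20)\log n$ of the stages with $Y_i^\pm\le M_0$.

It remains to find $h$ at each of the remaining scales. For large $L$, a line that visits $B_L$ during $[-3,5]$ starts from a particle counted in (a), and stays within $CM_0L^{1/20}$ of it. So only $O(L^{5/2+d/20})=o(L^3)$ points of $\Z^d\cap B_{L/2}$ violate (G2). We fix $L$ large enough to leave a point $h$, and then fix $M$ and $\eps$.
\end{proof}

Call a side tree \emph{$\delta$-small} if its lifetime and its displacement are at most $\delta$ in local coordinates. By \eqref{displ}, a side tree fails to be $\delta$-small with probability at most $C(\delta)/\ell$. So along lines of total duration $O(\ell)$, all side trees are $\delta$-small with probability bounded below.

\section{{\bf Analysis of near pairs}}\label{s:wire}

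In this section we prove Theorem \ref{wires}. Write $\ell_1$ for the scale in its statement, and take $\gamma=w$. The functions $a$ and $\bar a$ refer to the BBM with base links and extra links at all times. By Lemma \ref{moments} with $q$ large, we may add to the definition of regularity the condition
\begin{equation}\label{R5}
D_\ell(u)\le n^{w/2}\bar a(\ell)+k^2\qquad\text{for all $u$ and $\ell$.}
\end{equation}
The term $k^2$ covers the last generations, which have no extra links.

Let $\eta,c_0$ be as in Lemma \ref{barrier}. Choose $H\ge4$ so that a Brownian motion stays within $H/2$ of its start for unit time with probability at least $1-c_0/2$. Apply Lemma \ref{goodscales} with this $H$ and $w$, and include its conclusion in regularity.

\subsection{Grafting}
To \emph{graft} is to choose a point of the tree according to length measure, attach a new ordinary BBM there, and sample its links. The genealogy of a BBM has density $\exp(-2\cdot\text{total length})$. Hence integrating over graftings is the same, in expectation and up to a factor $2$, as summing over the subtrees above branch points that do not contain $V_n$.

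For an $\ell$-box $Q$, let $\mathfrak m_Q$ be the measure on pairs of graftings in $Q^+$, restricted so that each new tree survives for time $\ell/2$, as do the old descendants of its root. In a regular configuration, (R2) shows that $Q^+$ contains at most $\Lambda$ branch points whose two subtrees survive that long. Mark quantities in the new configuration by primes. Then \eqref{overlap} gives
\begin{equation}\label{mecke}
\E\sum_Q\int\EE'_Q\,d\mathfrak m_Q\le\Lambda\,\E\RR .
\end{equation}
By the same identity, graftings that produce an irregular configuration contribute $O(1/n)$ to the estimates below.

\begin{lemma}\label{graft}
In a regular configuration, let $x,y$ be $\ell_1$-near in generation $t\le n-k^2$. Let $\ell\ge k^2$ be good at $x$, and let $Q$ be the $\ell$-box containing $x$. Suppose that $x$ and $y$ lie in distinct families $X,Y$ founded at local time $-4$. Truncate these families at time $\min(T+2\ell,n)$.

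Then there is a set of graftings, of $\mathfrak m_Q$-measure at least $1/\Lambda$, on which
\begin{equation}\label{key}
v_{xy}^2\le C\,\mathfrak D\,(1+R_{xy}/r)^2\,(\EE_Q+\EE'_Q)
\end{equation}
whenever the new configuration is regular. Here $\mathfrak D=64n^{w/2}\bar a(\ell)+k^2$ and $r=\ell^{-2}$. If $(\ell/16,\ell/2]$ contains a record, we may take $r=c\,\bar a(\ell)$ instead.
\end{lemma}

\begin{proof}
Let $j$ be such a record if there is one, and let $j=\ell/2$ otherwise. We describe two trees $G_1,G_2$ in local coordinates. Each has a marked line that ends at time $-1$. All trees growing from these lines, including from their endpoints, are to be $\delta$-small, where $\delta=\min(\eps/4,\eta/32)$.

Let $x_*$ be the ancestor of $x$ at time $-3$, and $y_*$ the ancestor of $y$ at time $-2$. By (G1) both are anchors. Graft $G_1$ on the line of $x$ within time $\log^{-4}n$ after $x_*$. Graft $G_2$ on the line of $y$ within the same time after $y_*$. By (R1), the roots are within distance $1/\log n$ of these anchors. We impose three requirements.
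\begin{enumerate}
\item[(1)] Each marked line follows the segment from its anchor to $h$, within distance $\eps/4$, and arrives at time $-3+\eps/2$ or $-2+\eps/2$ respectively. Afterwards it stays in $B(h,H-1)$.
\item[(2)] If $j$ is a record, consider the first $j$ generations of the marked line of $G_1$ after its arrival. Together with their side trees, they satisfy the conclusion of Lemma \ref{barrier}.
\item[(3)] A base link joins $G_1$ to $G_2$ during $[-3/2,-1]$.
\end{enumerate}

Take the marked lines to be Brownian motions emitting side trees at rate $2$. Then all the requirements hold with probability at least $c$. For (1) this is the support theorem. For (2), the choice of $H$ leaves probability $c_0/2$. Conditioning the side trees to be small amounts to deleting the others, which only increases resistance. For (3), keep both lines very close to $h$ for a short time, and apply Lemma \ref{hit} at a small constant multiple of $\ell$. The resulting $c\sqrt\ell$ touching pairs carry a base link with high probability.

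By \eqref{many} and Cauchy--Schwarz, two ordinary BBMs contain such marked lines with probability at least $c\ell^{-2}$. Integrating over the two roots gives measure at least $c\log^{-8}n$.

The $j$ generations in (2) end before time $-2$. Let $X'$ consist of $X$ and the part of $G_1$ up to the $\lfloor\eta j\rfloor$-th of these generations. Let $Y'$ consist of $Y$, $G_2$, and the part of $G_1$ from the $j$-th of them onwards. By (G2) and (G3), every link between a new vertex and an old one lies within $X'$ or within $Y'$.

Consequently, the new network with $X',Y'$ shorted is equivalent to the old network with $X,Y$ shorted, plus one resistor between $X$ and $Y$. Its resistance is at least $\ell^{-2}$, because $G_1$ has at most $\Lambda\ell$ edges in each generation. Under (2) it is at least $a(j)/8\ge c\,\bar a(\ell)$. By \eqref{rankone}, $|\tilde v_{xy}|\le(1+R_{xy}/r)|\tilde v'_{xy}|$. Lemma \ref{elec}(i), applied to both networks, gives
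$$|v_{xy}|\le2\osc_Xf+2\osc_Yf+5(1+R_{xy}/r)\osc_{X'\cup Y'}f'.$$
By \eqref{R5}, each of the two families has resistance diameter at most $2\mathfrak D$ in its own subnetwork, both before and after the grafting. Afterwards they are joined by a base link. They lie in $Q^+$, so \eqref{local} gives \eqref{key}.
\end{proof}

\subsection{Proof of Theorem \ref{wires}}
We work in a regular configuration and divide the $\ell_1$-near pairs according to $R_{xy}$. Let $t$ be the generation of the pair.

\emph{Pairs with $R_{xy}<k^3$.} If $t<5k^3$, the pair is covered by \eqref{short}. Otherwise choose a scale $\ell\in[k^2,k^3]$ that is good at $x$. If $X=Y$, the pair is again covered by \eqref{short}. If not, Lemma \ref{graft} gives $v_{xy}^2\le k^C(\EE_Q+\EE_Q')$ on a set of graftings of measure at least $1/\Lambda$. A box contains at most $k^C$ pairs. By \eqref{overlap} and \eqref{mecke}, all these pairs contribute at most $k^C\rho^{-1}\E\RR$ to $\E S_{\ell_1}$. This is at most $\E\RR$ if $C_1$ is large.

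\emph{Pairs with $K\le R_{xy}<2K$, where $K=2^ik^3$.} By \eqref{R5} at the root, $\bar a(t)\ge Kn^{-w/2}/4$. Consider the scales $\ell$ with
\begin{equation}\label{window}
Kn^{-3w}\le\bar a(\ell)\le Kn^{-w}.
\end{equation}
By \eqref{abar} they satisfy $k^2\le\ell\le t/5$. Across these scales $\ell^{-\gamma}\bar a(\ell)$ grows by a factor of at least $cn^{w}$, and by at most $64$ from one scale to the next. So for at least $(w/5)\log n$ of them, $(\ell/16,\ell/2]$ contains a record. One of these scales is good at $x$. Assign the pair to this scale and to the $\ell$-box $Q$ containing $x$.

By \eqref{window} we have $4\mathfrak D+1<K$. Hence $X\ne Y$, and no base link joins the truncated families. By (R3), at most $J$ of the pairs assigned to $Q$ belong to a given pair of families. By (R1) and (R2), at most $\Lambda$ families are involved. So at most $\Lambda$ pairs are assigned to $Q$.

For each of them, Lemma \ref{graft} with $r\ge cKn^{-3w}$ gives
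$$I_{xy}\le v_{xy}^2/K\le Cn^{6w}(\EE_Q+\EE'_Q)$$
on a set of graftings of measure at least $1/\Lambda$. Sum over $Q$, $\ell$ and $K$, using \eqref{overlap} and \eqref{mecke}. These pairs contribute at most $\Lambda n^{6w}\E\RR$, and the theorem follows. \qed

\section{{\bf Analysis of near misses}}\label{s:miss}

In this section we prove Theorem \ref{gain}. Apply Lemma \ref{goodscales} with $H=1$ and $w=\kappa$, and include its conclusion in regularity. Call a pair counted in $S_1$ a \emph{near miss} if it is not joined by a path of at most $k^2$ unit resistors. By \eqref{short}, the other pairs contribute at most $k^C\rho^{-1}\RR\le\RR/k$.

A near miss $(x,y)$ lies in a generation $t>k^2/2$. So some scale $\ell\in[k,k^{3/2}]$ is good at $x$. We fix $\ell$ and bound the sum over the near misses for which it is good.

\subsection{Resampling a branch}
Let $T\in\ell\Z$ with $4\ell\le T\le n-k^2$, and let $u$ be a vertex of generation $T-3\ell$. An \emph{exit} of $u$ is a descendant of $u$ at time $T+3\ell$ that has descendants at time $T+4\ell$. Let $G(u)$ consist of the strict descendants of $u$ that are not in the family of an exit.

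Let $\G_u$ be the following information:
\begin{itemize}
\item the configuration outside $G(u)$, including the exits and the links between outside vertices;
\item the genealogy and branching times of the lines from $u$ to the exits.
\end{itemize}
Given $\G_u$, these lines are Brownian, conditioned on their endpoints. They emit a Poisson process of side trees that are extinct at time $T+4\ell$. If there are no exits, $G(u)$ is a BBM conditioned to be extinct at that time. Since $V_n\notin G(u)$, the backbone does not affect this description.

Let $Q(u)$ be the $\ell$-box with time interval $[T,T+\ell)$ whose cube contains $u$. Define
$$\Psi_Q=\EE_Q+\sum_{\substack{\{x',y'\}\subset Q^+\\ \text{counted in }S_\ell}}I_{x'y'},\qquad \Phi_u=\E\big[\Psi_{Q(u)}\mid\G_u\big].$$

\begin{lemma}\label{resample}
In a regular configuration, let $(x,y)$ be a near miss in a generation in $[T,T+\ell)$, with $\ell$ good at $x$. Let $u$ be the ancestor of $x$ at time $T-3\ell$. Then
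$$I_{xy}\le\Lambda\Phi_u+k^C\rho^{-1}\EE_{Q(u)}.$$
\end{lemma}

\begin{proof}
Families in this proof are founded at local time $-4$ and truncated at local time $5$. Let $X,Y$ be the families of $x,y$. They are distinct, because $(x,y)$ is a near miss.

We claim that a resampled copy $G'$ of $G(u)$ has no links to vertices outside $X$, with conditional probability at least $c$. If there are no exits, it suffices that $u$ dies before the next integer time without splitting.

Otherwise, (G1) shows that $u$ and the exits are anchors. By (G4) there are at most $M$ exits, and their lines do not branch after time $3-\eps$. We ask the lines to stay within $\eps/4$ of the following motion. They go straight from $u$ to $h$ during $[-3,-3+\eps/2]$, and wait at $h$. They then go straight to their exits during $[3-\eps/2,3]$.

Without conditioning on the endpoints, the part before time $3-\eps/2$ has probability at least $c$. This holds uniformly over genealogies with at most $M$ leaves, by the Cameron--Martin formula on each edge. The density of the exit positions, given the positions at time $3-\eps/2$, is always at most $C$, and is at least $c$ on this event. The last pieces are independent Brownian bridges. So the whole motion has conditional probability at least $c$. We also ask that all side trees be $(\eps/4)$-small. Now (G2) and (G3) prove the claim.

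Take such a $G'$ and mark the new network by primes. Let $\mathcal W$ consist of $X$, $Y$, and the families linked to the original $G(u)$. By (R1) and (R2) there are at most $\Lambda$ of them, and they lie in $Q(u)^+$. Their founders are pairwise $\ell$-near in the new configuration.

Short each family in $\mathcal W$, in both networks. The old shorted network is the new one with some edges added at $X$. Lemma \ref{elec}(ii) gives
$$\frac{\tilde v_{XY}^2}{\rho+\tilde R_{XY}}\le\sum_{W\in\mathcal W}\frac{(\tilde v'_{WY})^2}{\rho+\tilde R'_{WY}}.$$
Each family has diameter at most $18\ell$ in the tree. By Lemma \ref{elec}(i) and \eqref{local}, the shorting changes the voltages by at most $\Lambda(\ell\,\EE_{Q(u)})^{1/2}$ in the old network, and by at most $\Lambda(\ell\,\EE'_{Q(u)})^{1/2}$ in the new one. The resistance between two founders in the new network is at most $2\tilde R'_{WY}+\Lambda\ell$. Also $\tilde R_{XY}\le R_{xy}$ and $\Lambda\ell\le\rho$. Therefore
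$$I_{xy}\le\Lambda\Psi'_{Q(u)}+k^C\rho^{-1}\EE_{Q(u)}.$$
Averaging over $G'$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{gain}}
The error terms in Lemma \ref{resample} sum to at most $k^C\rho^{-1}\RR\le\RR/k$. It remains to bound the sum of $\Phi_u$ over the near misses.

For a near miss, no base link joins $X$ to $Y$ by time $T+5\ell$. By (R3), $X\times Y$ contains at most $J$ $1$-near pairs up to time $T+4\ell$. Order the tree depth first. Let $\Pi_x$ be the collection of subtrees that branch to the right of the line from $u$ to $x$ and are extinct at time $T+4\ell$. Then two events occur:
\begin{itemize}
\item[$\mathcal A_{xy}$:] at most $J$ vertices of $G(u)$, in generations in $[T,T+\ell)$, precede $x$ and are $1$-near to a vertex of $Y$;
\item[$\mathcal B_{xy}$:] no tree in $\Pi_x$ forms more than $J$ touching pairs with $Y$.
\end{itemize}
We now drop all other requirements. We sum $\Phi_u\mathbf 1_{\mathcal A_{xy}}\mathbf 1_{\mathcal B_{xy}}$ over all $1$-near pairs with $x\in G(u)$ in a generation in $[T,T+\ell)$ and $y\notin X$.

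Apply \eqref{many} to the line of $x$. Then $\Pi_x$ is a Poisson process of BBMs, emitted at rate $1$ and restricted to those extinct at time $T+4\ell$. Given the line, it is independent of the rest of the configuration. Changing $\Pi_x$ does not change $\G_u$, $Y$ or $\mathcal A_{xy}$. So we may replace $\mathbf 1_{\mathcal B_{xy}}$ by its conditional probability. By (R4) this is at most $n^{-c_2}$ outside a negligible event.

Given $u$ and $Y$, at most $J+1$ of the vertices $x$ in the sum satisfy $\mathcal A_{xy}$. In a regular configuration there are at most $\Lambda$ choices of $Y$ for each $u$, and at most $\Lambda$ choices of $y$ for each $x$. Let $\mathcal S_u$ be the event that $u$ has descendants at time $T$. Up to $O(1/n)$, the expected sum is at most
$$\Lambda n^{-c_2}\,\E\sum_{T,u}\Phi_u\mathbf 1_{\mathcal S_u}=\Lambda n^{-c_2}\,\E\sum_{T,u}\Psi_{Q(u)}\,\PP(\mathcal S_u\mid\G_u).$$
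If $u$ has no exit, the last probability is at most $C/\ell$. So by (R2), these probabilities sum to at most $\Lambda$ over the vertices $u$ with a given box $Q(u)$. Finally, $\sum_Q\Psi_Q\le\Lambda(\RR+S_\ell)$. Summing over $\ell$ proves the theorem with $c_1=\frac12\min(c_2,\kappa)$. \qed

\section{{\bf Comparison with the lattice}}\label{s:lattice}

\subsection{An embedding}
We first place the lattice tree inside $\TT$. The last step of the proof couples the spatial motion path by path, as in Berestycki, Hutchcroft and Jego \cite[Section 10]{BHJ}.

\begin{lemma}\label{embed}
There is a coupling of the lattice BRW with $\TT$ under which the following holds with probability $1-O(n^{-2})$. There is a map $\pi$ from the first $n$ generations of $\T$ to $\TT$ that sends each $V_i$ to the backbone point at time $i$. It changes heights, spatial positions and tree distances by at most $\Lambda$.
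\end{lemma}

\begin{proof}
\emph{Arms.} The \emph{arm} of a side tree is its leftmost longest line, together with the edge to its parent. The path $V_0,\dots,V_n$ is the arm of order $0$. The side trees along an arm of order $g$ supply arms of order $g+1$. The \emph{length} of an arm of positive order is its number of edges plus an independent uniform variable on $(0,1)$.

Given the length of such an arm, the collections of side trees at its vertices are independent. Consider the vertex at distance $u$ from the tip. Its collection has the same law as at a backbone vertex, conditioned on the arms to the left being shorter than $u$ and those to the right being shorter than $u+1$. Given their lengths, the side trees are independent Galton--Watson trees conditioned on their heights \cite{GK}.

The analogue in $\TT$ is Williams' decomposition \cite{AD}. Along the longest line of an excursion, side excursions of height $j$ appear at distance $u>j$ from the tip as a Poisson process of intensity $2j^{-2}\,dj\,du$. Along the backbone the constraint $u>j$ is absent.

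Put $b=\lceil\log^2n\rceil$. At a cost $O(n^{-3})$ in total variation, we assume that no arm is longer than $n^5$, and we condition each vertex to have at most $b$ children.

\emph{Rates.} Let $\theta_j$ be the probability that an ordinary tree reaches generation $j$. Expanding the generating function gives $\theta_j-\theta_{j+1}=\sigma^2\theta_j^2/2+O(\theta_j^3)$. Hence $1/\theta_j=\sigma^2j/2+O(\log j)$, and
\begin{equation}\label{height}
\sigma^2(\theta_j-\theta_{j+1})=2j^{-2}\big(1+O(j^{-1}\log j)\big).
\end{equation}
Reveal the side arms along an arm in decreasing order of length. Call a vertex \emph{occupied} at level $j$ if it carries a side arm longer than $j$. The conditional mean number of unrevealed side trees is at most $\sigma^2(1+O(1/j))$ at an unoccupied vertex, and at most $b$ at an occupied one. By \eqref{height}, as $j$ decreases, a new arm appears at $u$ at a rate
$$q_u(j)\le\begin{cases}2j^{-2}(1+Cj^{-1}\log n)&\text{if $u$ is unoccupied,}\\ Cb\,j^{-2}&\text{if $u$ is occupied.}\end{cases}$$
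The vertices are occupied independently, each with probability at most $C/j$. So with probability $1-O(n^{-3})$, for all arms and all $j$, any $m$ consecutive vertices include at most $b(1+m/j)$ occupied ones.

\emph{The coupling.} Put $\Delta_g=gb^3$. We match each arm of order $g\ge1$ and length $j>\Delta_g$ with the longest line of an excursion of height $j-\Delta_g$. We proceed by induction on $g$.

Suppose that an arm of order $g$ and length $j_0$ has been matched, and let $j>\Delta_{g+1}$. To each of its vertices $u$ we allot an interval $I_u(j)$ on the matched line, of length $q_u(j)(j-\Delta_{g+1})^2/2$. This length is at most $1-b^3/j$ if $u$ is unoccupied, and at most $Cb$ otherwise. So the lengths for $m$ consecutive vertices add up to at most $m+Cb^2$.

Place the intervals greedily, measuring distance from the tip. They can be made disjoint, with
$$I_u(j)\subset u-\Delta_g-\tfrac12b^3+[0,Cb^2].$$
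Only vertices with $j-1\le u\le j_0$ have positive rate. So the intervals lie in $(j-\Delta_{g+1},\,j_0-\Delta_g)$, which is exactly where side excursions of height $j-\Delta_{g+1}$ occur. For the backbone we number the vertices from the root, and take $I_u(j)\subset[u,u+Cb^2]$ as an interval of times.

Declare that a side arm of length $j$ appears at $u$ exactly when an excursion of height $j-\Delta_{g+1}$ is attached in $I_u(j)$. The intervals depend only on the longer arms, so these events occur at rate $q_u(j)$, as required. Shorter side trees are sampled separately. If the occupation bound ever fails, we abandon the coupling.

Map each matched arm isometrically onto its line, starting at the base, and send any excess to the tip. Map each unmatched side tree to the image of its parent. The error in heights and tree distances is $O(\Delta_{g+1})$ for each arm of order $g$ traversed.

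\emph{The number of orders.} An arm with $h$ edges has on average at most $C(h-j+1)j^{-2}$ side arms with $j$ edges. For $h\ge q$,
$$\sum_{j\le h}(h-j+1)j^{q-2}\le Ch^q/q^2 .$$
Fix $q$ large, and consider the arms with at least $q$ edges. The expected sum of the $q$-th powers of their edge counts at least halves from each order to the next. So with probability $1-O(n^{-3})$ no matched arm has order greater than $b$. The total error is then at most $\Lambda$.

\emph{Positions.} Given the two trees, couple the walk along each matched arm with the Brownian motion along its line. By \cite{Za}, a centred walk with identity covariance and an exponential moment can be kept within $\log^2n$ of a Brownian motion for $n^5$ steps, with failure probability smaller than any power of $n$. Together with the Brownian modulus of continuity, this gives an error of at most $\Lambda$ for each order.
\end{proof}

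\noindent{\bf Proof of Theorem \ref{lower}.}
Let $\Delta\le\Lambda$ be an integer larger than the square of the error in Lemma \ref{embed}. Rescale $\TT$ by $\Delta$ in time and by $\sqrt\Delta$ in space, and form the BBM of Section \ref{ss:bbm}. Put $m=\lfloor n/\Delta\rfloor-2$.

Send a vertex $U$ of generation $i\le n$ to the ancestor of $\pi(U)$ at rescaled time $\max(\lfloor i/\Delta\rfloor-2,0)$. This is a vertex of the BBM. With probability $1-O(n^{-2})$ the resulting map has three properties.
\begin{itemize}
\item Two vertices at the same site have images within rescaled distance $C\log n$. So the images are equal or $1$-near.
\item Neighbours in $\T$ have images at bounded tree distance.
\item Each fibre has diameter at most $\Lambda$ in $\T$. It therefore has at most $\Lambda$ elements, since $p$ has an exponential moment.
\end{itemize}

Choose one tree vertex at each site, taking the backbone vertex when there is one. A function on the network that defines $r^+(m)$ then pulls back to the trace, and its energy grows by a factor of at most $\Lambda$. By Dirichlet's principle, the resistance between $V_0$ and $V_m$ in that network is at most $\Lambda R_n$. The exceptional event contributes $O(1/n)$ to the mean. \qed

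\subsection{Proof of Theorem \ref{recursion}}
In this proof $\Lambda$ is a power of $\log N$. For $0\le t\le N$, take the vertices of $\T$ in generation $tm$ that have descendants in generation $(t+1)m$. Join each to its ancestor in generation $(t-1)m$, and divide positions by $\sqrt m$. We call the result the \emph{skeleton}.

Let $m\to\infty$ with $N$ fixed. The rescaled tree $\T$ converges to the tree underlying $\TT$ \cite{Du}. With the central limit theorem, this shows that the skeleton converges in law to the vertices of the BBM up to time $N$. We say that two skeleton vertices of one generation touch if they are within rescaled distance $1$.

For each $t\le N$, condition on the lines, with their positions, that go from generation $tm$ to generation $(t+1)m$. This determines the skeleton. The remaining trees die before the next multiple of $m$, and those attached at different vertices are conditionally independent.

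Choose one of the revealed lines from each skeleton vertex, and call its first $m/\log^2N$ steps the \emph{window} of that vertex. For large $m$ the following hold with probability at least $1-1/N$, by (R1), (R2) and Gaussian tails.
\begin{itemize}
\item Each skeleton vertex touches at most $\log^2N$ others, and has at most $\Lambda$ children in the skeleton.
\item Each window stays within $\sqrt m$ of its starting point.
\item The revealed lines have $o(m)$ branch points.
\end{itemize}

On this event, divide each window into $\lceil\log^2N\rceil$ nearly equal parts. Give each touching pair its own part in each of its two windows. Say that the pair is \emph{realized} if unrevealed trees attached to these two parts share a site.

Apply Lemma \ref{hit} with $\ell=\lfloor m/4\rfloor$ and $B=10$. Sum over the disjoint events that specify, in each part, the only tree that lives longer than $\ell/2$. We find that the pair is realized with conditional probability at least $c\log^{-8}N\ge\log^{-10}N$. Different pairs are realized independently. So the realized pairs dominate the base links in the definition of $r^-(N)$.

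Let $D^*$ be the maximum of $D_m(u)$ over the vertices $u$ in generations $0,m,\dots,Nm$. By Lemma \ref{moments}, $\|D^*\|_q\le CN^{2/q}\bar a(m)$.

Take a unit flow on the skeleton together with its realized pairs. Route the flow of each edge through the $m$-generation families of its endpoints. These families are edge-disjoint, and each serves at most $\Lambda$ edges. Thus $R_{(N+1)m}\le D^*\Xi$, where $\Xi$ is $1$ plus $\Lambda$ times the resistance of the skeleton network. The backbone alone gives $R_{(N+1)m}\le(N+1)D^*$. So we may truncate $\Xi$ at $N+1$, and set it equal to $N+1$ on the exceptional event.

For large $m$ we then have $1\le\Xi\le N+1$ and $\E\Xi\le\Lambda r^-(N)$. H\"older's inequality gives
$$a((N+1)m)\le CN^{3/q}\Lambda\,r^-(N)\,\bar a(m).$$
Take $q>6/\gamma$. \qed

\section{{\bf Proofs of Theorems \ref{main} and \ref{walk}}}\label{s:final}

All quantities now refer to the lattice, and $\zeta\ge0$ is defined by \eqref{zeta}.

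\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
Theorem \ref{lower} gives $a(n)\ge n^{\zeta-o(1)}$. For the opposite bound fix $\gamma$. Every large integer has the form $N-\lfloor N^\kappa\rfloor^2$. So Theorem \ref{stable}, with $\kappa$ small, gives arbitrarily large $N$ with $r^-(N)\le N^{\zeta+\gamma}$. Fix such an $N$.

Write $j=(N+1)m'+i$ with $0\le i\le N$. If $m'\ge m_0$, Theorem \ref{recursion} gives $a(j)\le N^{\zeta+2\gamma}\bar a(m')+N$. By \eqref{abar} it follows that
$$\bar a((N+1)m)\le N^{\zeta+2\gamma}\,\bar a(m)+C_Nm^\gamma\qquad\text{for all }m .$$
Iterating, $\bar a(n)\le Cn^{\zeta+2\gamma}$. Since $\gamma$ is arbitrary,
\begin{equation}\label{aexp}
a(n)=n^{\zeta+o(1)}.
\end{equation}
Lemma \ref{moments} and Borel--Cantelli also give
\begin{equation}\label{Dexp}
\Reff(n)\le D_n\le n^{\zeta+o(1)}\qquad\text{almost surely and in mean.}
\end{equation}

It remains to prove the almost sure lower bound, which implies the lower bound in mean. If $\zeta=0$, it follows from $\Reff(n)\ge1/\deg o$. So let $\zeta>0$, take $\gamma=\zeta/2$, and fix $\delta\in(0,1)$.

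By \eqref{aexp}, $\ell^{-\gamma}\bar a(\ell)=\ell^{\zeta/2+o(1)}$. By \eqref{abar}, at least $c\log n$ of the intervals $(8^i,8^{i+1}]$ in $[n^{1-\delta},n/2]$ contain records. Choose $c\log n/\log\log n$ records $j_1<j_2<\cdots$ in this range with $j_{i+1}\ge j_i\log^3n$, and put $j_0=0$. Let $\mathcal C_i$ be the event that
\begin{itemize}
\item the backbone segment $[j_i,2j_i]$, with its side trees, satisfies the conclusion of Lemma \ref{barrier}, and
\item no side tree born in $[2j_{i-1},j_i)$ reaches generation $j_i+\lfloor\eta j_i\rfloor$.
\end{itemize}
These events are independent, and each has probability at least $c$. With probability $1-O(\log^{-2}n)$, one of them occurs and, for every $i$, no side tree born before time $2j_{i-1}$ reaches generation $j_i$. In that case $\Reff(n)\ge\min_ia(j_i)/8\ge n^{(1-\delta)\zeta-o(1)}$.

Apply Borel--Cantelli along powers of $2$, and use the monotonicity of $\Reff$. This proves the lower bound. Finally, $\zeta<1$ by \cite[Theorem 1]{JN}. \qed

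\medskip
\noindent{\bf Proof of Theorem \ref{walk}.}
We use the standard volume and resistance arguments of \cite{BJKS,KM}. Let $\mathsf V(n)$ be the sum of the degrees of the sites in generations less than $n$. Its mean is $O(n^2)$. For $m=\lfloor n^{1-\delta}\rfloor$, each backbone vertex has at least $cm^2$ descendants in the first $m$ generations of its side trees with probability at least $c/m$, independently of the others. Hence $\mathsf V(n)=n^{2+o(1)}$ almost surely.

Fix a trace for which this estimate, \eqref{Dexp} and Theorem \ref{main} hold. Let $\tau_n$ be the time at which the walk reaches generation $n$, and let $\mathsf P,\mathsf E$ refer to the walk. By the commute time identity,
\begin{equation}\label{exit}
\max_x\mathsf E_x\tau_n\le CD_n\mathsf V(n)\le n^{2+\zeta+o(1)},
\end{equation}
where the maximum is over generations less than $n$.

Suppose that $\zeta>0$. The Green function of the walk killed at $\tau_n$, divided by the degree, satisfies $g(o,x)\ge\Reff(n)-D_m$ for $x$ in the first $m$ generations. With $m=\lfloor n^{1-\delta}\rfloor$ we get $\mathsf E_o\tau_n\ge\frac12\Reff(n)\mathsf V(m)$ for large $n$. So $\mathsf E_o\tau_n=n^{2+\zeta+o(1)}$. By \eqref{exit} and the Markov property,
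\begin{equation}\label{stay}
\mathsf P_o(\tau_n>n^{2+\zeta-\delta})\ge n^{-o(1)}\qquad\text{for every }\delta>0 .
\end{equation}
If $\zeta=0$, then \eqref{stay} follows from the Varopoulos--Carne bound \cite{LP}, and it gives the same estimate for $\mathsf E_o\tau_n$.

Let $\mathsf p_t$ be the heat kernel with respect to the degree measure. Cauchy--Schwarz gives $\mathsf p_{2t}(o,o)\ge\mathsf P_o(\tau_n>t)^2/\mathsf V(n)$. Together with \eqref{stay}, this yields $\mathsf p_{2t}(o,o)\ge t^{-2/(2+\zeta)-o(1)}$.

For the upper bound put $F=\mathsf p_{2t}(o,\cdot)+\mathsf p_{2t+1}(o,\cdot)$. Some site in a generation less than $n$ has $F\le2/\mathsf V(n)$. By the spectral theorem, the energy of $F$ is at most $C\mathsf p_{2t}(o,o)/t$. Hence
$$\mathsf p_{2t}(o,o)\le\frac2{\mathsf V(n)}+\Big(\frac{CD_n\,\mathsf p_{2t}(o,o)}t\Big)^{1/2},\qquad\text{so}\qquad \mathsf p_{2t}(o,o)\le\frac4{\mathsf V(n)}+\frac{CD_n}t .$$
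Taking $n=\lfloor t^{1/(2+\zeta)}\rfloor$ completes the proof. \qed

\end{document}
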